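\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PP}{\mathcal P}
\newcommand{\II}{\mathcal I}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\step}[2]{\smallskip\noindent{\it\underline{Part #1} $($\underline{#2}$)$.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\title[Singular periodic minimizers]{Singular minimizers of the periodic fractional perimeter: \\ conical pinching of nonlocal Delaunay surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
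\subjclass[2020]{49Q05, 49Q20, 35R11, 53A10}
\keywords{Constant nonlocal mean curvature, Delaunay surfaces, isoperimetric problem, singular minimizing cones}

\begin{document}

\begin{abstract}
We prove that volume constrained minimizers of the periodic fractional perimeter can be singular. For every $s\in(0,1)$ and in every sufficiently large dimension, the minimizer is unique up to a critical volume. Below that volume it is a periodic array of smooth drops. At the critical volume consecutive drops touch, and each contact point is the vertex of a double cone. Minimizing unduloids also converge to a singular minimizer of this kind. Minimizers therefore change topology continuously, through a singularity, which is impossible for the classical perimeter. It also follows that the rotationally symmetric double cone with zero nonlocal mean curvature minimizes the fractional perimeter in these dimensions.
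\end{abstract}

\maketitle

\section{Introduction}

Let $0<s<1$ and write $x=(x_1,x')\in\R\times\R^{n-1}$. For a set $E\subset\R^n$ which is $2\pi$-periodic in $x_1$, the fractional perimeter per period is
\begin{equation}\label{Ps}
\PP_s[E]:=\int_{E\cap\{|x_1|<\pi\}}dx\int_{\R^n\setminus E}\frac{dy}{|x-y|^{n+s}}.
\end{equation}
This periodic version of the functional of Caffarelli, Roquejoffre, and Savin \cite{CRS} is due to D\'avila, del Pino, Dipierro, and Valdinoci \cite{DDDV}. Its first variation is the nonlocal mean curvature
\[
H_s[E](x):=PV\int_{\R^n}\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{n+s}}\,dy .
\]
Cabr\'e, Csat\'o, and Mas \cite[Theorem 1.1]{CCM} proved that $\PP_s$ has a minimizer under the constraint $|E\cap\{|x_1|<\pi\}|=\mu$, for every $\mu>0$. They also proved that, after a translation, each minimizer has the form
\begin{equation}\label{form}
E=\{|x'|<u(x_1)\},\qquad u\ \text{even, periodic, and nonincreasing on half a period.}
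\end{equation}
We always assume that this translation has been made. There are then three possibilities:
\begin{itemize}
\item[---] $E$ is an \emph{array of drops}: $u$ vanishes near $\pi$.
\item[---] $E$ is a \emph{necklace}: $u>0$ in $(0,\pi)$ and $u(\pi^-)=0$.
\item[---] $E$ is \emph{connected}: $u(\pi^-)>0$. If $u$ is not constant, we call $E$ an \emph{unduloid}.
\end{itemize}
The regularity of these minimizers was not settled in \cite{CCM}. Nor is it known how they pass from drops to connected sets as $\mu$ increases. The corresponding transition for surfaces of constant nonlocal mean curvature is a basic question left by the perturbative constructions in \cite{CFSW,CFW1,CFW2}; see \cite{Fall}.

Our main result shows that, in large dimensions, minimizers are not always smooth, and that the transition takes place through the singular ones.

\begin{theorem}\label{main}
Let $s\in(0,1)$. There exists $n_0(s)$ such that, for every $n\ge n_0(s)$, there are volumes $0<\mu_*\le\mu^*<|B_4|$ with the following properties.
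\begin{itemize}
\item[$(i)$] For $0<\mu<\mu_*$ the minimizer $E_\mu$ is unique. It is an array of drops with smooth boundary.
\item[$(ii)$] For $\mu=\mu_*$ and for $\mu=\mu^*$ the minimizer $E_\mu$ is unique and is a necklace. Its boundary is smooth except at the points $(2k+1)\pi e_1$, $k\in\Z$. Its blow-up at each of these points is a double cone $\{|x_1|>\alpha|x'|\}$ with $0<\alpha<+\infty$.
\item[$(iii)$] For $\mu^*<\mu\le|B_4|$ every minimizer is a smooth unduloid.
\item[$(iv)$] The map $\mu\mapsto E_\mu$ is continuous from $(0,\mu_*]$ to $L^1_{\rm loc}$. As $\mu\downarrow\mu^*$, the minimizing unduloids converge to $E_{\mu^*}$.
\end{itemize}
The radii of the balls of volumes $\mu_*$ and $\mu^*$ tend to $\pi$ as $n\to\infty$.
\end{theorem}

By \cite{DPW}, there is exactly one $\alpha=\alpha(n,s)>0$ for which the double cone has zero nonlocal mean curvature. Since blow-ups of minimizers are minimizing, we obtain the following consequence.

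\begin{corollary}\label{cone}
For every $s\in(0,1)$ and $n\ge n_0(s)$, the cone $\{|x_1|>\alpha(n,s)|x'|\}$ minimizes the $s$-perimeter in every ball of $\R^n$.
\end{corollary}

Theorem \ref{main} follows, by a continuity argument, from our second result.

\begin{theorem}\label{unique}
Let $s\in(0,1)$, $n\ge n_0(s)$, and $0<\mu\le|B_4|$. If a minimizer of volume $\mu$ is an array of drops or a necklace, then it is the only minimizer of that volume.
\end{theorem}

We do not compute $n_0(s)$. We expect that $\mu_*=\mu^*$, but we do not prove it. Our results do not address the classification of minimizers in low dimensions.

\subsection{Comparison with earlier results}

For the classical perimeter, periodic minimizers are smooth in all dimensions. They are arrays of balls, cylinders, or unduloids; see Pedrosa and Ritor\'e \cite{PR}. A chain of tangent spheres is never a minimizer, and the topology of minimizers changes by a jump. Singular classical isoperimetric regions do exist for specially constructed metrics \cite{Niu}. In Theorem \ref{main} the space is flat and the minimizer is a set of revolution. We know of no earlier example of a singular isoperimetric set for the fractional perimeter.

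For \eqref{Ps}, small minimizers are close to balls in measure \cite{DDDV}. Seo \cite{Seo1,Seo2} proved that straight cylinders are the only minimizers for large volumes, as conjectured in \cite{CCM}. Bruera \cite{Br} studied the stability of planar strips and of nearby critical points, and Alcover and Bruera \cite{AB} treated anisotropic kernels. Theorem \ref{main} concerns the intermediate volumes at which the topology changes.

D\'avila, del Pino, and Wei \cite{DPW} constructed the nonlocal Lawson cones, which include the cone in Corollary \ref{cone}, and studied their stability; see also \cite{GQWZ}. Minimality has recently been proved for a Lawson cone in $\R^7$ \cite{Pal} and for the Simons cone with $s$ close to $1$ \cite{NP}; see also \cite{dPW}. Corollary \ref{cone} holds for every $s$, and it concerns a cone whose link is disconnected. No area-minimizing cone in $\R^n$, $n\geq3$, has this property.

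\subsection{The mechanism behind uniqueness}

One period of a minimizer is star-shaped, with a radial function $\rho$. The fractional perimeter is a convex function of $\rho^{n-s}$. We join two minimizers by a segment in this variable, and we compare the gain from convexity with two losses.

The first loss comes from the volume constraint. It is concentrated near the equator of the drop, where the spectral gap of the sphere beats it by a factor close to $2$. The second comes from the attraction between consecutive drops. At distance $r$ from the axis it has size $w^{-1-s}$, where $w$ is the width of the gap between the drops. On the other hand, the weight $r^{n-2}$ yields a Hardy inequality with a gain of size $(n/r)^{1+s}$. The attraction itself forces any gap which reaches the axis to satisfy $w\gg r/n$, and so the gain prevails. This last fact has no local counterpart.

The polar representation of the perimeter and the spectrum on the sphere are taken from Figalli, Fusco, Maggi, Millot, and Morini \cite{FFMMM}. We also use the two-point rearrangement of Baernstein and Taylor \cite{BT} and, as in \cite{CCM,Seo2}, the representation of the kernel by Gaussians. A change of topology through a cone was proposed by Kol \cite{Kol} for black strings, and large dimension is a familiar asymptotic regime in that setting \cite{EST}. We use no result from these last two works.

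\subsection{Plan of the paper}
\begin{itemize}
\item[---] Section \ref{s:prelim} recalls the regularity theory and computes the nonlocal mean curvature of sets of revolution as $n\to\infty$.
\item[---] Section \ref{s:shape} gives estimates for minimizers which are uniform in $n$.
\item[---] Section \ref{s:unique} contains the proof of Theorem \ref{unique}.
\item[---] Section \ref{s:main} contains the proofs of Theorem \ref{main} and Corollary \ref{cone}.
\end{itemize}

\section{Minimizers and their nonlocal mean curvature}\label{s:prelim}

Let $W=W_t=(W_1,W')=(W_1,W_2,W'')$ be a centered Gaussian vector in $\R^n$ with covariance $2t\,{\rm Id}$, and let $G_t$ be its density. We use the kernel
\[
K(y):=\int_0^\infty G_t(y)\,\frac{dt}{t^{1+s/2}}=\frac{c_{n,s}}{|y|^{n+s}},\qquad c_{n,s}=2^s\pi^{-n/2}\,\Gamma\Big(\frac{n+s}2\Big).
\]
We put $\II(A,A'):=\int_A\int_{A'}K(x-y)\,dy\,dx$ and $P(A):=\II(A,A^c)$. It is convenient to allow any period $2L$. For a $2L$-periodic set $E$ we write
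\[
\Omega:=\{|x_1|<L\},\qquad D:=E\cap\Omega,\qquad F(E):=\II(D,E^c).
\]
Thus $F=c_{n,s}\PP_s$ when $L=\pi$. At a $C^2$ boundary point $X$,
\begin{equation}\label{Hheat}
H[E](X):=c_{n,s}H_s[E](X)=\int_0^\infty\big(1-2\,\Prob(X+W_t\in E)\big)\frac{dt}{t^{1+s/2}}.
\end{equation}
Let $h_n:=H[B_1]$. By scaling, $H[B_R]=h_nR^{-s}$ and $P(B_1)=\frac n{n-s}h_n|B_1|$. We will use the fractional isoperimetric inequality \cite{AL,FS}, which states that balls minimize $P$ for given volume.

Sets of revolution are identified with their sections in the half-plane of coordinates $(x,r)=(x_1,|x'|)$.

\begin{proposition}\label{known}
Let $n\ge3$, let $E$ be a minimizer of volume $V$, and set $\Lambda:=F(E)/V$.
\begin{itemize}
\item[$(a)$] If $E'$ is periodic and has volume $V'$ per period, then
\begin{equation}\label{stretch}
F(E')\ge\Lambda V'\quad\text{if }V'\le V,\qquad F(E')\ge F(E)\,(V'/V)^{1-\frac s{n-1}}\quad\text{if }V'\ge V.
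\end{equation}
\item[$(b)$] $E$ and $E^c$ satisfy density estimates at boundary points. For fixed $n$, $s$, and $L$, these estimates are locally uniform in $V$. In particular, $u$ is bounded.
\item[$(c)$] Blow-ups of $E$ at boundary points are $s$-minimizing cones. If a blow-up is a half-space, then $\partial E$ is smooth near the point.
\item[$(d)$] Away from the axis, $\partial E$ is smooth and $H[E]$ equals a constant $\lambda$, with $(1-\frac s{n-1})\Lambda\le\lambda\le\Lambda$.
\end{itemize}
\end{proposition}

\begin{proof}
On $(\R/2L\Z)\times\R^{n-1}$, $F$ is a multiple of $\int|\xi|^s|\widehat{\chi_E}|^2$. Hence the map $x'\mapsto\kappa x'$ multiplies $F$ by at most $\kappa^{n-1}$ if $\kappa\ge1$, and by at most $\kappa^{n-1-s}$ if $\kappa\le1$. Stretching $E'$ to the volume $V$ gives $(a)$.

By $(a)$, $E$ minimizes the $s$-perimeter in small balls up to an error $C|E\triangle E'|$. For such almost minimizers, the density estimates, the convergence of blow-ups to minimizing cones, and the improvement of flatness are proved in \cite{CRS,CG} and \cite[Section 3]{FFMMM}. The singular set is closed and has dimension at most $n-3$ by \cite{SV}. On the regular set the curvature is a constant, the Lagrange multiplier, and the boundary is smooth; see \cite{BFV,CN}.

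A singular point off the axis would generate a singular sphere of dimension $n-2$, so there is none. The bounds on $\lambda$ follow by differentiating \eqref{stretch} along a smooth variation.
\end{proof}

We take $E$ to be open, with the boundary given by the density estimates. We will often use the following consequence of \eqref{form}: if $(x,r)\in\partial E$ and $0\le x\le L$, then
\begin{equation}\label{mono}
[0,x)\times[0,r)\subset E\qquad\text{and}\qquad\big((x,L]\times(r,+\infty)\big)\cap\overline E=\varnothing .
\end{equation}

The next lemma says that, in large dimensions, the curvature at distance $r$ from the axis is determined at the scale $r/n$. Let $\Phi$ be the standard normal distribution function, and set
\[
c_s:=\int_0^\infty\big(1-2\Phi(-\sqrt{t/2})\big)\frac{dt}{t^{1+s/2}}\in(0,+\infty).
\]

\begin{lemma}\label{contact}
Given $\delta,A>0$, there exists $M\ge1$ such that the following holds for $n\ge M$. Let $E$ be a set of revolution, and let $X=(x,r)$, with $r>0$, be a $C^2$ boundary point whose outer normal $\nu=(\nu_1,\nu_r)$ has $\nu_r\ge0$. Put $\ell:=r/n$. By a tangent disc we mean an open disc of the half-plane, of radius at least $M\ell$, with $X$ on its boundary.
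\begin{itemize}
\item[$(a)$] If $E^c$ contains a tangent disc, then $\ell^sH[E](X)\ge c_s\nu_r^s-\delta$.
\item[$(b)$] If $E$ contains a tangent disc, then $\ell^sH[E](X)\le c_s\nu_r^s+\delta$.
\item[$(c)$] Suppose that $E$ contains a tangent disc, that $\nu_r\le1/M$, and that every point of $E^c$ within distance $M\ell$ of $X$ in the half-plane has first coordinate in $[x-A\ell,x+A\ell]$. Then $H[E](X)<0$.
\end{itemize}
\end{lemma}

\begin{proof}
In the half-plane, the point $X+\ell W_t$ has coordinates $X+\ell Y$, where
\[
Y=\Big(W_1,\ \sqrt{(n+W_2)^2+|W''|^2}-n\Big).
\]
By \eqref{Hheat}, $\ell^sH[E](X)=\int_0^\infty(1-2\,\Prob(X+\ell Y\in E))\,t^{-1-s/2}dt$. Write $Z:=(W_1,W_2)$. For fixed $t$, $Y\to Z+(0,t)$ in law as $n\to\infty$.

We need a bound for $t\le1$ which is uniform in $n$. If $|Z|\le1/2$, then $Y=Z+(0,\xi)$ with $0\le\xi\le\zeta:=|W''|^2/n$. The variable $\zeta$ is independent of $Z$, and $\zeta+\zeta^2$ has mean at most $Ct$. Given a unit vector $e$, let $Z_e$ and $Z_\perp$ be the components of $Z$ along $e$ and orthogonal to $e$. If $|Z|\le1/2$ and $Z_e>2(\zeta+\zeta^2+Z_\perp^2)$, then $Y\cdot e>|Y|^2/2$, that is, $Y$ lies in the unit disc centered at $e$. This event has probability at least $\frac12-C\sqrt t$. Consequently, $1-2\,\Prob(X+\ell Y\in E)$ is at least $-C\min\{\sqrt t,1\}$ in case $(a)$, and at most $C\min\{\sqrt t,1\}$ in cases $(b)$ and $(c)$.

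If a statement failed, it would fail along a sequence with $M,n\to\infty$ and $\nu$ convergent. The rescaled discs then tend to a half-plane, and the above bounds allow us to use Fatou's lemma. Since
\[
\int_0^\infty\big(1-2\,\Prob(Z\cdot\nu+t\nu_r<0)\big)\frac{dt}{t^{1+s/2}}=c_s\nu_r^s,
\]
we get a contradiction in cases $(a)$ and $(b)$. In case $(c)$ the limiting normal is $(\pm1,0)$, and $\liminf\Prob(X+\ell Y\in E)\ge\frac12+\Prob(W_1>A)$ for each $t$. Hence $\limsup\ell^sH[E](X)<0$, again a contradiction.
\end{proof}

Applying $(a)$ and $(b)$ at the equator of the unit ball, we find that $h_n=(c_s+o(1))\,n^s$.

\section{The shape of minimizers in large dimensions}\label{s:shape}

In this section and the next we dilate the minimizer so that its volume per period is $V=|B_1|$. If $\mu=|B_R|$, then $L=\pi/R$. Thus $\mu\le|B_4|$ gives
\[
L\ge3/4 .
\]
The dimension is always assumed to be large. Unless otherwise indicated, the constants $c,C>0$ depend only on $s$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $L$ and in the minimizer $E$.

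We begin with two simple bounds. Choose $R'\ge1$ with $|B_{R'}\cap\Omega|=V$. Then $R'\le1+e^{-cn}$, since an exponentially small fraction of the ball lies outside $\Omega$. The union of the periodic translates of $B_{R'}$ is a competitor, and its energy is at most $P(B_{R'})$. Therefore
\begin{equation}\label{upper}
F(E)\le(1+e^{-cn})P(B_1)\qquad\text{and}\qquad\lambda\le\Lambda\le(1+C/n)\,h_n .
\end{equation}
Next, for every $X\in\R^n$,
\begin{equation}\label{far}
\int_0^\infty\Prob\big(|W_1|\ge\tfrac18,\ X+W_t\in E\big)\frac{dt}{t^{1+s/2}}\le e^{-cn}.
\end{equation}
Indeed, $\Prob(X+W_t\in E)\le C(1+t^{-1/2})(4\pi t)^{-(n-1)/2}V$ and $V\le(C/n)^{n/2}$. So this probability is at most $e^{-n}$ for $t\ge C'/n$, with $C'$ large. For $t\le C'/n$ we use instead $\Prob(|W_1|\ge\frac18)\le2e^{-1/(256t)}$.

\begin{lemma}\label{tail}
We have $u\le1-c$ in $[\frac12,L]$. Moreover, for some $c_0=c_0(s)>0$,
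\begin{equation}\label{deficit}
P(D)\le P(B_1)+e^{-c_0n}V .
\end{equation}
Both $\lambda$ and $\Lambda$ are equal to $(1+o(1))h_n$.
\end{lemma}

\begin{proof}
The volume constraint and the monotonicity of $u$ give $u(\frac18)^{n-1}\le4|B_1|/|B_1^{n-1}|\le C/\sqrt n$. Hence
\[
u\le1-\frac{\log n}{3n}<r_1:=1-\frac{\log n}{4n}\qquad\text{in }[\tfrac18,2L-\tfrac18].
\]
Take $0\le\psi\le1$ supported in $[\frac14,2L-\frac14]$ and equal to $1$ in $[\frac12,2L-\frac12]$, with $|\psi''|\le C_0$ and $(\psi')^2\le C_0\psi$. Let $\delta_0:=\min\{\frac14,1/C_0\}$. We claim that $u\le r_1-\delta_0\psi$ in $[\frac18,2L-\frac18]$.

Otherwise, for some $\delta\in(0,\delta_0]$, the graph of $\varphi:=r_1-\delta\psi$ touches $E$ from outside at a point $X=(x,\varphi(x))$ with $\psi(x)>0$. Let $B$ be the ball centered on the axis and tangent to this graph at $X$. Its radius is
\[
\varphi\sqrt{1+(\varphi')^2}\le r_1-\delta\psi+\tfrac12\delta^2C_0\psi\le r_1 .
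\]
By \eqref{Hheat},
\[
\lambda\ge h_nr_1^{-s}-2\int_0^\infty\Prob(X+W_t\in E\setminus B)\,\frac{dt}{t^{1+s/2}}.
\]
Thanks to \eqref{far}, we only need to estimate the part of this event where $|W_1|\le\frac18$. There, with $\varphi$ and $\varphi'$ evaluated at $x$,
\[
-W_1^2\le(\varphi+W_2)^2+|W''|^2-\varphi^2-2\varphi\varphi'W_1\le CW_1^2 .
\]
Conditioning on $W_1$ and $W''$, we see that the probability is at most $C\sqrt t+\Prob(|W_2|>\frac14)\le C\sqrt t$.

The upper inequality also gives $|W'|^2\le C(|W_1|+|W_2|)$. Since $\Prob(|W'|^2\le(n-1)t)\le e^{-cn}$, the probability is at most $e^{-cn}+4e^{-cn^2t}$ as well. We use the first bound for $t\le C'n^{-2}\log n$ and the second one for larger $t$, with $C'$ large. This yields
\[
\lambda\ge h_n\Big(1+\frac{s\log n}{4n}\Big)-Cn^{s-1}\sqrt{\log n},
\]
which contradicts \eqref{upper}. The claim follows, and with it the first assertion.

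Now $P(D)=F(E)+\II(D,E\setminus\Omega)$. By \eqref{far}, the points of $D$ with $|x_1|\le L-\frac18$ contribute at most $e^{-cn}V$ to the last term. The remaining points contribute at most
\[
C|B_1^{n-1}|(1-c)^{n-1}\int_0^{1/8}h^{-s}\,dh\le e^{-cn}V .
\]
Together with \eqref{upper}, this proves \eqref{deficit}. Since $P(D)\ge P(B_1)$, we also get $F(E)\ge P(B_1)-e^{-cn}V$. The last assertion now follows from Proposition \ref{known}$(d)$.
\end{proof}

For $r>0$, let $g(r)\in[0,L]$ be half the length of the section of $D$ at distance $r$ from the axis. Thus $D=\{|x|<g(r)\}$. The half-width of the gap between consecutive periods is
\[
w(r):=L-g(r).
\]
The function $w$ is nondecreasing. The minimizer is \emph{not connected}, in the terminology of the Introduction, exactly when $w(r)>0$ for all $r>0$.

\begin{lemma}\label{lip}
For every $\delta>0$ there is $C_\delta$ such that, for $n$ large,
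\begin{equation}\label{lipeq}
w(r')-w(r)\le C_\delta\,(r'-r+r'/n)\qquad\text{if }0<r<r'\le1-\delta .
\end{equation}
In particular, $D\subset\{|x_1|\le C\}$.
\end{lemma}

\begin{proof}
Let $r\le1-\delta$ and $\ell=r/n$. It suffices to prove that $w(r+\ell)\le w(r)+4M\ell$ for some $M=M(\delta)$, and then to iterate.

Suppose that this fails, and put $x_0:=g(r)-2M\ell$. Then $(x_0,r)\in E$, while the half-strip $[x_0-M\ell,x_0+M\ell]\times(r+\ell,+\infty)$ does not meet $\overline E$. Slide a disc of radius $M\ell$, centered on the line $x=x_0$, from far away towards the axis until it touches $\partial E$. At that moment its center is at distance at least $r+M\ell$ from the axis, and the contact point is at a distance between $r$ and $r+\ell$. So $\nu_r\ge1-1/M$ at the contact point.

If $M$ and $n$ are large, Lemma \ref{contact}$(a)$ gives $\lambda\ge c_sn^s(1-\delta/2)^{-s}$. This contradicts Lemma \ref{tail}. The last assertion follows from \eqref{lipeq}, because $g(1-c)\le\frac12$ by Lemma \ref{tail}.
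\end{proof}

We next show that $\partial E$ is exponentially close to the unit sphere near its equator. The quantitative isoperimetric inequality of \cite{FFMMM} does not come with the dependence on $n$ that we need, so we argue directly.

\begin{lemma}\label{band}
There exists $a=a(s)>0$ such that $\big||X|-1\big|\le e^{-cn}$ for every $X\in\partial E$ with $|X_1|\le a$.
\end{lemma}

\begin{proof}
Let $\eta:=e^{-\varepsilon n}$, where $\varepsilon$ and $a$ are small constants to be chosen. Let $u_0:=\sup u$, and take $b$ with $(\eta,b)\in\partial E$.

\step{1}{No spike at the equator}
We claim that $u_0\le b+C\eta$. Let $X:=(0,u_0)\in\partial E$. Since $E\subset\{r\le u_0\}$, the integrand in \eqref{Hheat} is nonnegative. Suppose that $u_0-b>A^2\eta$. Then $X+W_t\in E$ requires either $\operatorname{dist}(W_1,2L\Z)\le\eta$ or $W_2\le-A^2\eta$. If $A$ is a large absolute constant, this has probability at most $\frac14$ for $t\in[A^2\eta^2,2A^2\eta^2]$. Thus $\lambda\ge c\eta^{-s}$, contradicting \eqref{upper}.

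The claim, the volume constraint, and Lemma \ref{lip} give $1-o(1)\le b\le e^{2\varepsilon}$.

\step{2}{Two-point rearrangement}
We show that, for a large constant $A$,
\begin{equation}\label{circle}
|x^2+r^2-b^2|\le A\eta\qquad\text{if }(x,r)\in\partial E\text{ and }0\le x\le a .
\end{equation}
Suppose that \eqref{circle} fails at $(x,r)$. If $x^2+r^2>b^2+A\eta$, then $x^2\ge\eta$ by Part 1, and we set
\[
z:=x-\eta,\qquad\tilde z:=2\eta,\qquad\varrho^2:=b^2-x^2+A\eta/2 .
\]
If $x^2+r^2<b^2-A\eta$, then $x\ge\eta$ by \eqref{mono}, and we set
\[
z:=x+\eta,\qquad\tilde z:=\eta/2,\qquad\varrho^2:=b^2-x^2-A\eta/2 .
\]
Write points of $\R^n$ as $(x_1,x_2,x'')$. Let $\sigma$ be the reflection which fixes the origin and $x''$, and which maps $(z,0)$ to $(\tilde z,\sqrt{z^2-\tilde z^2})$. Define
\[
Q:=\big\{|(x_1,x_2)-(z,0)|<\eta/10,\ \big||x''|-\varrho\big|<\eta/10\big\}.
\]
Apply \eqref{mono} at $(x,r)$ and at $(\eta,b)$. In the first case it gives $Q\subset D$ and $\sigma Q\subset D^c$. In the second case it gives $Q\subset D^c$ and $\sigma Q\subset D$.

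Let $\tilde Q$ be the image of $\sigma Q$ under $(x_1,x_2,x'')\mapsto(-x_1,-x_2,x'')$. This map preserves $D$ and commutes with $\sigma$. Hence one of the sets $Q$, $\tilde Q$ lies in $D\setminus\sigma D$ and the other lies in $\sigma D\setminus D$. They are on the same side $\Pi$ of the mirror, at distance at least $\eta/2$ from it.

The two-point rearrangement $D^\sigma$ is defined to be $D\cup\sigma D$ in $\Pi$ and $D\cap\sigma D$ outside $\Pi$. It has volume $V$. Grouping the points $X,Y,\sigma X,\sigma Y$ in the definition of $P$, we find
\[
P(D)-P(D^\sigma)=2\int_{\Pi\cap D\setminus\sigma D}dX\int_{\Pi\cap\sigma D\setminus D}dY\,\big(K(X-Y)-K(X-\sigma Y)\big).
\]
The integrand is nonnegative. For $X\in Q$ and $Y\in\tilde Q$ we have $|X-\sigma Y|^2\ge(1+c\eta^2)|X-Y|^2$. Since $P(D^\sigma)\ge P(B_1)$, \eqref{deficit} yields
\begin{equation}\label{polar}
e^{-c_0n}V\ge c\,\eta^2\,\II(Q,\tilde Q).
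\end{equation}

Fix $X\in Q$, and consider the points $Y\in\tilde Q$ for which the angle $\gamma$ between $X''$ and $Y''$ lies in $[\sqrt a/2,\sqrt a]$. For these points $|X-Y|^2\le(1+Ca)\varrho^2\gamma^2$ and $\sin\gamma\ge e^{-a}\gamma$. Since $c_{n,s}|\Sph^{n-4}|\ge1$, integration in polar coordinates gives $\int_{\tilde Q}K(X-Y)\,dY\ge\eta^3e^{-Can}$. Also $|Q|\ge\eta^3e^{-Can}V$, because $\varrho\ge1-Ca^2-o(1)$. Thus \eqref{polar} gives $e^{-c_0n}\ge c\,\eta^8e^{-Can}$. This is false if $\varepsilon$ and $a$ are small, and \eqref{circle} follows.

\step{3}{The radius}
By \eqref{circle}, \eqref{mono}, and Lemma \ref{lip}, the volume of $D\cap\{|x_1|>a\}$ is at most $e^{-cn}|B_b|$. Therefore $V=(1+O(e^{-cn}))|B_b|$, and $|b-1|\le e^{-cn}$.
\end{proof}

\begin{lemma}\label{limit}
For every $\delta>0$ we have $g(r)=\min\{L,\sqrt{1-r^2}\}+o(1)$, uniformly for $0<r\le1-\delta$. If $E$ is not connected, then $L\ge1-o(1)$.
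\end{lemma}

\begin{proof}
Consider minimizers $E_j$ in dimensions $n_j\to\infty$, with $L_j\to L\in[\frac34,+\infty]$. By Lemma \ref{lip}, a subsequence of the functions $g_j$ converges uniformly on each interval $(0,1-\delta]$. The limit $g_\infty$ is nonincreasing and locally Lipschitz. By Lemma \ref{band}, it agrees with $g_0(r):=\sqrt{1-r^2}$ near $r=1$. In particular, it is positive.

Let a smooth function $\varphi$ touch $g_\infty$ strictly from above at a point $\bar r\in(0,1)$ where $g_\infty(\bar r)<L$. Then translates of the curve $x=\varphi(r)$ touch $E_j$ from outside, at points which tend to $(g_\infty(\bar r),\bar r)$. For each fixed $M$ and for large $j$, $E_j^c$ contains a tangent disc at the contact point. Lemmas \ref{contact}$(a)$ and \ref{tail} give $\nu_r\le\bar r$ in the limit. Since $\nu_r=-\varphi'/\sqrt{1+(\varphi')^2}$, this means that $\varphi'(\bar r)\ge g_0'(\bar r)$.

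If $\varphi$ touches from below, the same argument with Lemma \ref{contact}$(b)$ gives $\varphi'(\bar r)\le g_0'(\bar r)$. Hence $(g_\infty-g_0)'=0$ in the viscosity sense on $\{g_\infty<L\}$. It follows that $g_\infty=\min\{L,g_0\}$.

If the sets $E_j$ are not connected, then $g_j<L_j$ everywhere. The argument with contact from below then applies at every $\bar r\in(0,1)$, since no lower bound on the gap is needed to fit a disc inside $E_j$. So $g_\infty-g_0$ is nonincreasing, and $L\ge g_\infty\ge g_0$ in $(0,1)$. Thus $L\ge1$.
\end{proof}

The last estimate of this section is the one that has no local analogue.

\begin{lemma}\label{gap}
Let $A>0$. If $n$ is large, depending on $A$ and $s$, and $E$ is not connected, then $w(r)\ge Ar/n$ for all $r\in(0,\frac12]$.
\end{lemma}

\begin{proof}
Suppose that $w(r_*)<A\ell_*$, where $\ell_*:=r_*/n$. Let $\varphi(r):=16A\ell_*\,(r/r_*-\frac14)_+^2$. Maximize $L-x-\varphi(r)$ over the points of $E^c$ with $0\le x\le L$ and $r\le\frac34r_*$.

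The maximum is positive, because $w(r_*/4)>0$. Therefore it can only be attained where $r<r_*/2$. By monotonicity, it is attained at some $X=(x,r)\in\partial E$ with $r\ge r_*/4$.

At $X$, a translate of the curve $x=-\varphi(r)$ touches $\partial E$ from inside $E$. We have $|\varphi'|\le CA/n$ and $|\varphi''|\le CA/(nr_*)$. So, for each fixed $M$ and for large $n$, $E$ contains a tangent disc at $X$ and $\nu_r\le1/M$. Moreover, near $X$ the set $E^c$ lies in the strip $|x_1-L|\le A\ell_*$, and $\ell_*\le4r/n$. Lemma \ref{contact}$(c)$, with $8A$ in place of $A$, gives $\lambda<0$. This contradicts Lemma \ref{tail}.
\end{proof}

\section{Uniqueness of minimizers which are not connected}\label{s:unique}

Let $E_0$ and $E_1$ be minimizers with the same period and with volume $V=|B_1|$. They have the same value of $\Lambda$. Assume that $E_1$ is not connected.

By \eqref{mono}, the sets $D_i=E_i\cap\Omega$ are star-shaped. Let $\rho_i$ be their radial functions on $\Sph:=\Sph^{n-1}$. These depend only on the angle $\theta\in[0,\pi/2]$ defined by $\cos\theta=|\omega_1|$. By Lemmas \ref{band} and \ref{limit}, after decreasing $a$,
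\begin{equation}\label{rho}
\tfrac12\le\rho_i\le2\quad\text{in }\Sph,\qquad|\rho_i-1|\le e^{-cn}\quad\text{in }\BB:=\{|\omega_1|\le4a\}.
\end{equation}
We also put $\OO:=\{|\omega_1|\ge2a\}$.

Let $N:=n-s$. For $\tau\in[0,1]$ define
\[
y_\tau:=(1-\tau)\rho_0^N+\tau\rho_1^N,\qquad\rho_\tau:=y_\tau^{1/N},\qquad z_\tau:=\partial_\tau\log\rho_\tau=\frac{y_1-y_0}{Ny_\tau},\qquad q_\tau:=\rho_\tau^nz_\tau^2 .
\]
Let $D_\tau\subset\Omega$ be the set with radial function $\rho_\tau$, and let $E_\tau$ be its periodic extension. The boundary point $X_\tau:=\rho_\tau\omega$ is described by $x_\tau:=\rho_\tau\cos\theta$ and $r_\tau:=\rho_\tau\sin\theta$. Its distance to $\partial\Omega$ is $d_\tau:=L-x_\tau$. In this section a prime on a function denotes evaluation at $\omega'$, or at $\theta'$. The gain from convexity is
\[
\GG(\tau):=\int_\Sph\int_\Sph(\rho_\tau\rho_\tau')^n\,K(X_\tau-X_\tau')\,(z_\tau-z_\tau')^2\,d\omega\,d\omega' .
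\]

\begin{lemma}\label{second}
Let $\beta(\tau):=\frac12\min\{\tau,1-\tau\}$. Then
\begin{equation}\label{key}
\int_0^1\beta\,\GG\,d\tau\le\int_0^1\beta\int_\Sph q_\tau\big(s\Lambda+CLd_\tau^{-1-s}\big)\,d\omega\,d\tau ,
\end{equation}
and the left-hand side is finite.
\end{lemma}

\begin{proof}
For a function $f$ on $[0,1]$, put $\delta f:=\frac12(f(0)+f(1))-f(\frac12)$. If $f$ is $C^2$, then $\delta f=\int_0^1\beta\,\partial_\tau^2f\,d\tau$. We omit the index $\tau$.

Since $|D|=\frac1n\int\rho^n$, we have $\partial_\tau|D|=\int\rho^nz$. The identity $\rho^nz=\rho^s(y_1-y_0)/N$ then gives
\[
\partial_\tau^2|D|=s\int_\Sph q\ge0 .
\]
In particular $|D_{1/2}|\le V$. By \eqref{stretch}, the function $F(E_\tau)-\Lambda|D_\tau|$ is nonnegative at $\tau=\frac12$, and it vanishes at the endpoints. Writing $F(E)=P(D)-J$, with
\[
J:=\sum_{k\ne0}\II(D,D+p_k),\qquad p_k:=2Lke_1,
\]
we obtain
\begin{equation}\label{mid}
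\delta P\le\Lambda\,\delta|D|+\delta J .
\end{equation}

In polar coordinates, $P(D)=\frac12\iint\Psi(\rho,\rho')\,d\omega\,d\omega'$, where for $\omega\ne\omega'$
\[
\Psi(\rho,\rho'):=\Big(\int_0^\rho\!\int_{\rho'}^\infty+\int_\rho^\infty\!\int_0^{\rho'}\Big)(tt')^{n-1}K(t\omega-t'\omega')\,dt'\,dt .
\]
This function is homogeneous of degree $N$, and $\Psi_{\rho\rho'}=-2(\rho\rho')^{n-1}K(X-X')$. As a function of $(y,y')$ it is homogeneous of degree one. Its Hessian in the direction $(v,v')$ is therefore $-yy'\Psi_{yy'}(v/y-v'/y')^2$. It follows that
\[
\partial_\tau^2\Psi=2(\rho\rho')^nK(X-X')(z-z')^2 .
\]
By Tonelli's theorem, $\delta P=\int\beta\,\GG\,d\tau$. This is finite by \eqref{deficit}.

To estimate $\delta J$, we may assume that the right-hand side of \eqref{key} is finite. Let $U_k:=K*\chi_{D+p_k}$. We write $J$ in polar coordinates and differentiate twice for almost every fixed $(\omega,\omega')$. This gives $\delta J=\int\beta\,j\,d\tau$, where
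\[
j:=2\sum_{k\ne0}\int q\,\big(sU_k(X)+X\cdot\nabla U_k(X)\big)\,d\omega+2\sum_{k\ne0}\iint(\rho\rho')^nzz'\,K(X-X'-p_k)\,d\omega\,d\omega' .
\]
In the last sum we use $2zz'\le z^2+z'^2$ and the symmetry $k\mapsto-k$. We also use
\[
\int\rho'^nK(X-X'-p_k)\,d\omega'=\frac d{d\kappa}\Big|_{\kappa=1}\int_{\kappa D}K(X-p_k-Y)\,dY=-sU_k(X)-(X-p_k)\cdot\nabla U_k(X),
\]
which follows from the homogeneity of $K$. For fixed $n$ and $L$, these formulas bound all the terms absolutely by a multiple of $\int q\,d^{-1-s}$, so the use of Fubini's theorem is justified. After cancellation,
\[
j\le2\int_\Sph q\,\sum_{k\ne0}2Lk\,\partial_1U_k(X)\,d\omega .
\]

The integral of $K(h,\cdot)$ over $\R^{n-1}$ is $c_{1,s}|h|^{-1-s}$, which does not depend on $n$. Moreover, $\partial_1K(X-\cdot)$ has constant sign in $\Omega+p_k$. Hence
\[
|\partial_1U_k(X)|\le C\int_{|h-2Lk|<L}|X_1-h|^{-2-s}\,dh .
\]
Summing in $k$, we get $j\le CL\int q\,d^{-1-s}$. Now \eqref{mid} gives \eqref{key}.
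\end{proof}

We bound $\GG$ from below in two steps. The first is a Hardy inequality away from the equator.

\begin{lemma}\label{hardy}
For $\tau\in[\frac14,\frac34]$,
\[
\int_\OO\Big(\frac n\theta\Big)^{1+s}q_\tau\,d\omega\le C\,\GG(\tau)+Cn^{s-1}\int_\Sph q_\tau\,d\omega .
\]
\end{lemma}

\begin{proof}
Let $M$ be a large constant. Take $\theta>0$ with $\cos\theta\ge a$, and take
\[
\theta'\in I(\theta):=\big[(1+M/n)\theta,\ (1+2M/n)\theta\big].
\]
We denote by $\Delta$ the increment from $\theta$ to $\theta'$. For $i=0,1$, the function $r_i$ is nondecreasing in $\theta$ and $x_i$ is nonincreasing. Thus
\[
\frac M{2n}\le\Delta\log\tan\theta=\Delta\log r_i+|\Delta\log x_i|\le\frac{CM}n .
\]
In this range, $x_i\ge c$ and $r_i\le1-c$ by \eqref{rho}. So \eqref{lipeq} gives $|\Delta\log x_i|\le C\theta\,(\Delta\log r_i+1/n)$. If $M$ is large, we deduce
\begin{equation}\label{steps}
\frac{cM}n\le\Delta\log r_\tau\le\frac{CM}n,\qquad|\Delta\log x_\tau|\le\frac{CM\theta}n ,
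\end{equation}
first for $\tau=0,1$. These bounds extend to all $\tau$, because $r_\tau^N$ and $x_\tau^N$ are affine in $\tau$. We now omit $\tau$, and we fix $M$ so large that the weight $m(\theta):=r^{n-2}(n/\theta)^{1+s}$ satisfies $m(\theta')\ge16\,m(\theta)$.

The integral of $K(X-\cdot)$ over the $(n-2)$-sphere generated by rotating $X'$ about the axis is
\[
c_{n,s}|\Sph^{n-3}|\,r'^{\,n-2}\int_0^\pi\frac{\sin^{n-3}\gamma\;d\gamma}{\big((\Delta x)^2+(\Delta r)^2+4rr'\sin^2(\gamma/2)\big)^{(n+s)/2}} .
\]
Restrict the integral to $\gamma\in[n^{-1/2},2n^{-1/2}]$. There $\sin^{n-3}\gamma\ge c\gamma^{n-3}$, and by \eqref{steps} the expression in parentheses is at most $(1+C/n)r^2\gamma^2$. Since $c_{n,s}|\Sph^{n-3}|\ge c\,n^{1+s/2}$, the whole quantity is at least $c\,(n/\theta)^{2+s}$. Denoting by $\langle\cdot\rangle$ the average over $\theta'\in I(\theta)$, we conclude that
\begin{equation}\label{jumps}
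|\Sph^{n-2}|\int_{\{\cos\theta\ge a\}}m\,\big\langle(z-z')^2\big\rangle\,d\theta\le C\,\GG .
\end{equation}

Let $0\le\chi\le1$ be a fixed Lipschitz function of $\theta$ which vanishes for $\cos\theta\le a$ and equals $1$ for $\cos\theta\ge2a$. Put $\zeta:=\chi z$. For every $f\ge0$, Fubini's theorem gives $\int\langle f\rangle\,d\theta\le\int f\,d\theta$. Hence, integrating over $\{\cos\theta\ge a\}$,
\[
\int m\,\zeta^2\le2\int m\,\big\langle(\zeta-\zeta')^2\big\rangle+\frac18\int m\,\zeta^2 .
\]
The last term is finite, and we absorb it on the left. Finally, $\zeta-\zeta'=\chi\,(z-z')+(\chi-\chi')z'$. The first summand is controlled by \eqref{jumps}. The second is at most $C|z'|/n$ in absolute value, and it vanishes unless $\theta\ge c$. Since $q\,d\omega$ is comparable to $|\Sph^{n-2}|r^{n-2}z^2\,d\theta$, the lemma follows.
\end{proof}

The second step is a Poincar\'e inequality with an asymptotically sharp constant. Consider the quadratic form
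\[
\EE(\zeta):=\int_\Sph\int_\Sph K(\omega-\omega')(\zeta-\zeta')^2\,d\omega\,d\omega' .
\]
It is diagonal in spherical harmonics. By \cite[Section 2]{FFMMM}, its eigenvalues in degrees one and two are
\[
\lambda_1=s\,h_n\qquad\text{and}\qquad\lambda_2=\frac{2n}{n-s}\,\lambda_1 .
\]
Let $\varrho:=|\omega-\omega'|$. The Funk--Hecke formula gives $\lambda_1=\int K\varrho^2\,d\omega'$ and $\lambda_2=\frac{2n}{n-1}\int K(\varrho^2-\varrho^4/4)\,d\omega'$. Therefore
\begin{equation}\label{moments}
\int_\Sph K\varrho^2\,d\omega'\le Cn^s,\qquad\int_\Sph K\varrho^4\,d\omega'=\frac{4(1-s)}{n-s}\,\lambda_1\le Cn^{s-1}.
\end{equation}

\begin{lemma}\label{poincare}
For $\tau\in[\frac14,\frac34]$,
\[
(2-o(1))\,s\Lambda\int_\Sph q_\tau\le\GG(\tau)\qquad\text{and}\qquad\int_\OO\Big(\frac n\theta\Big)^{1+s}q_\tau\le C\,\GG(\tau).
\]
\end{lemma}

\begin{proof}
The second inequality follows from the first one and Lemma \ref{hardy}. We omit $\tau$.

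\step{1}{Truncation of the kernel}
Let $T:=e^{-cn}$, with $c$ as in \eqref{rho}. Put $K^T:=\int_T^\infty G_t\,t^{-1-s/2}dt$, and let $\EE^T$ be the corresponding form, with eigenvalues $\lambda_k^T$. Since $|X-X'|^2=\rho\rho'\varrho^2+(\rho-\rho')^2$, \eqref{rho} gives
\begin{equation}\label{compare}
(\rho\rho')^nK(X-X')\ge(1-o(1))\,K^T(\omega-\omega')\qquad\text{for }\omega,\omega'\in\BB .
\end{equation}
The Funk--Hecke coefficients of $G_t(\omega-\omega')$ are proportional to the modified Bessel functions $I_{k+n/2-1}(1/2t)$, which decrease with $k$. Hence $\lambda_k^T\ge\lambda_2^T$ for $k\ge2$.

The distribution of $\varrho$ under $d\omega'$ is dominated by $|\Sph^{n-2}|\varrho^{n-2}d\varrho$. Thus $\int_\Sph G_t\,\varrho^2\,d\omega'\le Cn\sqrt t$, and $\lambda_2-\lambda_2^T\le Cn\,T^{(1-s)/2}$. By Lemma \ref{tail}, $\lambda_2^T=(2+o(1))s\Lambda$.

\step{2}{Localization}
Let $0\le\psi\le1$ be a fixed Lipschitz function of $|\omega_1|$ which equals $1$ for $|\omega_1|\le2a$ and vanishes for $|\omega_1|\ge3a$. Put $\zeta:=\psi z$.

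For $\omega,\omega'\in\BB$ with $|\omega_1|\ge|\omega_1'|$, write $\zeta-\zeta'=\psi'\,(z-z')+(\psi-\psi')z$. The last term vanishes unless $\omega\in\OO$. So
\[
(\zeta-\zeta')^2\le(1+n^{-1/2})(z-z')^2+C\sqrt n\,\varrho^2z^2\chi_\OO(\omega).
\]
If $\omega\notin\BB$, then $(\zeta-\zeta')^2\le C\varrho^4\zeta'^2$. By \eqref{compare}, \eqref{moments}, and Lemma \ref{hardy},
\begin{equation}\label{Eup}
\EE^T(\zeta)\le(1+o(1))\,\GG+Cn^{s+1/2}\int_\OO q+Cn^{s-1}\int_\Sph q\le(1+o(1))\,\GG+o(n^s)\int_\Sph q .
\end{equation}

\step{3}{The mean of $\zeta$}
The two minimizers have the same volume, so $\int(\rho_1^n-\rho_0^n)=0$. By the mean value theorem, $\rho_1^n-\rho_0^n=n\hat\rho^{\,s}yz$ for some $\hat\rho$ between $\rho_0$ and $\rho_1$. This equals $(1+o(1))nz$ in $\BB$, and its absolute value is at most $Cn\rho^n|z|$ everywhere. Hence
\[
\Big|\int_\Sph\zeta\Big|\le o(1)\int_\BB|z|+C\int_\OO\rho^n|z| .
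\]
We have $\int_\Sph\rho_i^n=|\Sph|$, while $\rho_i^n=1+o(1)$ in $\Sph\setminus\OO$, and $|\OO|=o(|\Sph|)$. It follows that $\int_\OO\rho^n\le\int_\OO(\rho_0^n+\rho_1^n)=o(|\Sph|)$. By the Cauchy--Schwarz inequality, $(\int\zeta)^2\le o(|\Sph|)\int q$.

Since $\zeta$ is even, it has no component of degree one. Therefore
\[
\EE^T(\zeta)\ge\lambda_2^T\Big(\int_\Sph\zeta^2-\frac1{|\Sph|}\Big(\int_\Sph\zeta\Big)^2\Big)\ge\lambda_2^T\Big((1-o(1))\int_\Sph q-\int_\OO q\Big).
\]
We use Lemma \ref{hardy} once more for the last term. Comparing with \eqref{Eup}, we obtain the first inequality of the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Put $q:=q_{1/2}$ and $\overline\GG:=\int_{1/4}^{3/4}\beta\,\GG\,d\tau<+\infty$. Recall that $q_\tau=\rho_\tau^s(y_1-y_0)^2/(N^2y_\tau)$. Since $y_\tau\ge2\beta(\tau)(y_0+y_1)$, we have
\begin{equation}\label{qtau}
\beta(\tau)\,q_\tau\le Cq\qquad\text{for all }\tau\in(0,1).
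\end{equation}
Moreover, $q_\tau$ is comparable to $q$ for $\tau\in[\frac14,\frac34]$, and $q_\tau=(1+o(1))q$ in $\BB$ for all $\tau$. As $\int_{1/4}^{3/4}\beta=\frac3{32}$, Lemma \ref{poincare} gives
\begin{equation}\label{gain}
s\Lambda\int_\BB q\le\Big(\frac{16}3+o(1)\Big)\overline\GG,\qquad n^s\int_\Sph q+\int_\OO\Big(\frac n\theta\Big)^{1+s}q\le C\,\overline\GG .
\end{equation}
We now estimate the two terms on the right-hand side of \eqref{key}.

\step{1}{The volume term}
Since $\int_0^1\beta=\frac18$, \eqref{qtau} and \eqref{gain} give
\[
s\Lambda\int_0^1\beta\int_\Sph q_\tau\le\Big(\frac18+o(1)\Big)s\Lambda\int_\BB q+Cn^s\int_\OO q\le\Big(\frac23+o(1)\Big)\overline\GG .
\]

\step{2}{The attraction between periods}
If $L\ge3$, then $d_\tau\ge L/3$ and $Ld_\tau^{-1-s}\le C$. By \eqref{qtau} and \eqref{gain}, the corresponding term in \eqref{key} is $o(1)\overline\GG$. So we assume that $L\le3$.

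Fix a small $\theta_0\in(0,\frac14)$. Since $E_1$ is not connected, Lemma \ref{limit} gives $L\ge1-o(1)$. Applied to both minimizers, the same lemma then gives
\[
d_\tau\ge\min\{d_0,d_1\}\ge c(\theta_0)>0\qquad\text{for }\theta\ge\theta_0 .
\]
This region therefore contributes $o(1)\overline\GG$.

Let $\theta<\theta_0$. Then $\theta/4\le r_1\le\frac12$, and Lemma \ref{gap} with $A=4/\theta_0$ yields
\[
\bar d:=\min\{d_1,1/n\}\ge\frac{\theta}{n\theta_0}.
\]
We claim that
\begin{equation}\label{claim}
\int_0^1\beta\,q_\tau\,d_\tau^{-1-s}\,d\tau\le C\,q\,\bar d^{\,-1-s}.
\end{equation}
If $y_0\le y_1$, then $d_\tau\ge d_1$, and \eqref{claim} follows from \eqref{qtau}. Assume that $y_0>y_1$. The function $(x_\tau/L)^N$ is affine in $\tau$ and is at most $1$. Hence
\[
\frac{Nd_\tau}L\ge1-\Big(\frac{x_\tau}L\Big)^N\ge\tau\Big(1-\Big(\frac{x_1}L\Big)^N\Big)\ge c\,\tau\min\{Nd_1,1\},
\]
that is, $d_\tau\ge c\,\tau\bar d$. For $\tau\ge\frac12$ we use \eqref{qtau}. For $\tau\le\frac12$ we have $y_\tau\ge y_{1/2}$, and thus $q_\tau\le Cq$. Since $\int_0^{1/2}\tau\cdot\tau^{-1-s}\,d\tau<+\infty$, \eqref{claim} follows.

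By \eqref{claim} and \eqref{gain}, the region $\{\theta<\theta_0\}$ contributes at most $C\theta_0^{1+s}\,\overline\GG$, where $C$ does not depend on $\theta_0$.

\step{3}{Conclusion}
Inserting these bounds in \eqref{key}, we obtain
\[
\overline\GG\le\Big(\frac23+C\theta_0^{1+s}+o(1)\Big)\overline\GG .
\]
We first choose $\theta_0$ with $C\theta_0^{1+s}\le\frac16$, and then take $n$ large. It follows that $\overline\GG=0$. By \eqref{gain}, $q=0$ almost everywhere, and hence $E_0=E_1$.
\end{proof}

\section{Existence of singular minimizers}\label{s:main}

We return to the period $2\pi$, and we fix $n\ge n_0(s)$.

\begin{proof}[Proof of Theorem \ref{main}]
We proceed in three parts.

\step{1}{Compactness}
Let $E_j$ be minimizers with volumes $\mu_j\to\mu>0$. By Proposition \ref{known}$(b)$, their profiles are uniformly bounded. Being monotone on half a period, they converge almost everywhere along a subsequence. The minimal energy is continuous in the volume by \eqref{stretch}. So, by Fatou's lemma, the limit $E$ is a minimizer of volume $\mu$.

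A minimizer is an array of drops, a necklace, or a connected set according to whether the point $\pi e_1$ is exterior to it, on its boundary, or interior to it. By the uniform density estimates, if $\pi e_1$ is interior or exterior to $E$, then the same is true of $E_j$ for large $j$. Hence:
\begin{equation}\label{open}
\text{if $E$ is an array of drops, or is connected, then so is $E_j$ for large $j$.}
\end{equation}

\step{2}{The critical volumes}
Write $\mu=|B_R|$, so that $L=\pi/R$ in the scaling of Section \ref{s:shape}. Fix a small $\delta>0$. By Lemma \ref{limit}, for large $n$ all minimizers are arrays of drops if $R\le\pi-\delta$, and all are connected if $\pi+\delta\le R\le4$. Define
\begin{align*}
\mu_*&:=\sup\{\mu:\ \text{all minimizers with volume in }(0,\mu]\text{ are arrays of drops}\},\\
\mu^*&:=\inf\{\mu\le|B_4|:\ \text{all minimizers with volume in }[\mu,|B_4|]\text{ are connected}\}.
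\end{align*}
Then $|B_{\pi-\delta}|\le\mu_*\le\mu^*\le|B_{\pi+\delta}|$. This proves the last assertion of the theorem.

Let $\mu\uparrow\mu_*$. By Part 1 we obtain a minimizer of volume $\mu_*$ which is not connected. By Theorem \ref{unique}, it is the only minimizer of that volume. If it were an array of drops, then by \eqref{open} so would be all minimizers with volume close to $\mu_*$. This contradicts the definition of $\mu_*$. Hence it is a necklace.

Similarly, by \eqref{open} and the definition of $\mu^*$, some minimizer of volume $\mu^*$ is not connected. It is unique by Theorem \ref{unique}. Being unique, it is the limit of the connected minimizers as $\mu\downarrow\mu^*$. By \eqref{open} it is not an array of drops, so it is a necklace.

The uniqueness in $(i)$ is given by Theorem \ref{unique}, and $(iv)$ follows from uniqueness and Part 1. By Lemma \ref{limit}, the connected minimizers in $(iii)$ have nonconstant profile.

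\step{3}{Regularity}
All minimizers are smooth away from the axis, by Proposition \ref{known}$(d)$. The boundary of a connected minimizer does not meet the axis, which completes $(iii)$.

At a pole of a drop, \eqref{mono} shows that each blow-up is a convex cone of revolution. Its nonlocal mean curvature vanishes, so it is a half-space. By Proposition \ref{known}$(c)$ the boundary is smooth there, which completes $(i)$.

Finally, consider a necklace. Each blow-up at $\pi e_1$ is a cone of revolution which is even in $x_1$ and whose sections increase with $|x_1|$. By the density estimates, neither this cone nor its complement is negligible. Therefore it equals $\{|x_1|>\alpha|x'|\}$ for some $0<\alpha<+\infty$. In particular, $\pi e_1$ is a singular point. The cone has zero nonlocal mean curvature, so $\alpha=\alpha(n,s)$ by \cite{DPW}, and the blow-up is unique. This completes $(ii)$.
\end{proof}

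\begin{proof}[Proof of Corollary \ref{cone}]
The cone is the blow-up of $E_{\mu_*}$ at $\p i e_1$. It is $s$-minimizing by Proposition \ref{known}$(c)$.
\end{proof}

\end{document}
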